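# A box criterion for quantitative homogenization of forced mean curvature flow at every forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove quantitative homogenization for mean curvature flow driven through a random field of possibly impenetrable obstacles. The forcing is bounded, Lipschitz, stationary and of finite range, and the only further hypothesis is a criterion on a single box. The result holds in every dimension $d\ge2$, needs no isotropy, and has no exceptional values of the driving force. The effective speed is Hölder continuous in the direction and in the force. Arrival times of flat fronts at distance $t$ are linear up to $O(\sqrt t\log t)$, and general fronts homogenize at the rate $\varepsilon^{1/8}|\log\varepsilon|^{1/4}$. In the plane, our criterion follows from the ballisticity criterion of Fischer and Ingmanns, who obtained homogenization for isotropic media and almost every force. In all dimensions it holds for sparse Poisson obstacles.

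**MSC2020:** 35B27, 53E10, 60K35, 35R60.

## 1. Introduction

We study sets in $\mathbb R^d$ whose boundary moves with outward normal velocity
$$V=H+F(x,\nu),\qquad F=F_{uni}-F_{obst}.\tag{1.1}$$
Here $\nu$ is the outer normal, $H$ is the mean curvature (negative for balls), and $F_{obst}$ is a stationary random field with finite range of dependence. The forcing may be negative, so the interface can be pinned locally and leave islands behind. If the driving force is strong enough, one expects the main front to follow a deterministic law
$$V=\bar v(\nu)\tag{1.2}$$
on large scales.

Fischer and Ingmanns obtained the first result of this kind that allows actual obstacles. In [FI25] they derive (1.2) from an effective minimum speed of propagation. In [FI26] they deduce such a speed, for $d=2$, from a criterion on thin boxes. Their homogenization theorem has three limitations.

1. It covers only almost every $F_{uni}$. The proof needs Hölder continuity of the speed at the given force, and monotonicity provides this only almost everywhere.
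2. The medium must be statistically isotropic.
3. For actual obstacles, its hypothesis has been verified only in the plane.

We prove a homogenization theorem without these limitations. The following is an informal version of our hypothesis, which Section 3.3 makes precise.

**Box criterion.** There are a length $L$ and a time $\tau$ such that the following two properties hold with probability close to one.

- **Growth of the bulk.** A non-shrinking subset of $[-L,L]^d$ covers $[-3L,3L]^d$ by time $\tau$, up to islands.
- **No fast fingers.** If an advancing front gets from the boundary of $[-3L,3L]^d$ to $[-L,L]^d$ within time $2\tau$, then it covers the smaller box, up to islands, a bounded time later.

**Theorem 1.1 (Informal main result).** *Let $d\ge2$. Let $F$ be bounded, Lipschitz, stationary and of finite range, and assume the box criterion. Then (1.1) homogenizes almost surely to (1.2), with a positive speed $\bar v\in C^{0,1/2}(\mathbb S^{d-1})$. On the scale $\varepsilon^{-1}$, and ignoring islands of diameter $O(|\log\varepsilon|)$, the error in the rescaled arrival times is $O(\varepsilon^{1/8}|\log\varepsilon|^{1/4})$ for compact unions of large balls and $O(\varepsilon^{1/2}|\log\varepsilon|)$ for half-spaces.*

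In the plane, the first half of the criterion suffices. This gives the following consequence.

**Corollary 1.2.** *Let $d=2$ and let $F$ be bounded, Lipschitz, stationary and of finite range. Assume that (1.1) satisfies the box criterion of [FI26], or the effective minimum speed assumption of [FI25]. Then the conclusions of Theorem 4.1 hold for $F+\xi$ for every $\xi\ge0$, and $\bar v$ is locally Hölder continuous in $\xi$.*

Our second application holds in all dimensions.

**Theorem 1.3 (Poisson obstacles).** *Let $d\ge2$ and let $\{X_i\}$ be a Poisson process of intensity $\rho$. Let $\varphi(x,\nu)\ge0$ be Lipschitz and vanish for $|x|\ge\frac12$, and set $F_{obst}(x,\nu)=\max_i\varphi(x-X_i,\nu)$. There are $\rho_0,C_*>0$, depending only on $d$, such that the conclusions of Theorem 4.1 hold for every $\rho\le\rho_0$ and every constant $F_{uni}\ge C_*\rho^{1/d}$. In this range $\bar v$ is locally Hölder continuous in $F_{uni}$.*

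For $d=2$, the threshold has the order $\sqrt\rho$ of the depinning force [CDO22]. We do not claim that it is optimal for $d\ge3$.

### 1.1. Structure of the paper

Section 2 reviews earlier work. Sections 3 and 4 contain the assumptions and the main theorem, and Section 5 collects comparison arguments. Section 6 proves an interior gradient estimate. Section 7 combines it with the criterion, and Section 8 deduces a finite speed of propagation along the front. Section 9 completes the proof of the main theorem. Section 10 proves the two applications.

## 2. Related literature

### 2.1. Homogenization of forced mean curvature flow

Lions and Souganidis [LS05] treated periodic media under the condition $\inf(F^2-(d-1)|DF|)>0$, which gives a uniform Lipschitz bound. Caffarelli and Monneau [CM14] showed that $\inf F>0$ suffices in the plane. They also showed that it does not suffice for $d\ge3$, because thin fingers can outrun the bulk. The second half of our criterion excludes this mechanism.

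For finite-range random media, Armstrong and Cardaliaguet [AC18] proved homogenization with an algebraic rate under the Lions–Souganidis condition. Their effective speed has every Hölder exponent below $2/7$. Feldman [Fel19] treated flat fronts in the plane for $\inf F>0$, with an error $t^{2/3}$ and a logarithmic modulus of continuity for $\bar v$. Neither result allows local pinning. The theorem of [FI25] does allow it and gives the rate $\varepsilon^{1/9-}$.

In the plane, our hypothesis follows from that of [FI25]. For $d\ge3$ we do not know whether this is so. Like the homogenization theorem of [FI25], ours is restricted to a constant curvature coefficient, which we take to be one.

### 2.2. Origin of the methods

The overall scheme, a martingale bound followed by approximate additivity for flat fronts, is that of [AC18]. It goes back to work of Kesten [Kes93] and Alexander [Ale97] on first passage percolation. Stable sets, the disregard of islands, and the martingale argument in the presence of obstacles come from [FI25]. Lemma 5.1 and its planar use in Section 10 are variants of the stitching argument of [FI26].

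The proof of our gradient estimate adapts the integral method for minimal graphs [BDM69, Tru72]. It uses the regularization of Evans and Spruck [ES91] and Huisken's monotonicity formula [Hui90]. Global gradient bounds that grow exponentially with the total elapsed time are known [HH18, Fel19], whereas ours involves only a local waiting time. The weighted distance in Section 8 is in the spirit of Ilmanen's localized avoidance principle [CCMS24, Appendix C]. The detours around bad clusters follow Antal and Pisztora [AP96].

## 3. Setting and Assumptions

We write $B_r(x)$ for open balls, $Q_r(x)=x+[-r,r]^d$, $\mathbb H_e=\{x\cdot e\le0\}$ and $a\wedge b=\min\{a,b\}$. A set is *$r$-fat* if it is a union of closed balls of radius $r$.

### 3.1. Set evolutions and arrival times

For a bounded Lipschitz forcing $F$, consider the level-set equation
$$\partial_tu+\mathcal L_F[u]=0,\qquad \mathcal L_F[u]=-\operatorname{tr}\big((I-\nu\otimes\nu)D^2u\big)+F(x,\nu)|Du|,\qquad\nu=\frac{Du}{|Du|},\tag{3.1}$$
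in the viscosity sense. If $S=\{u(\cdot,0)\le0\}$, its evolution is $\mathscr R_t(S)=\mathscr R^F_t(S)=\{u(\cdot,t)\le0\}$.

A *subflow* is a family $(A_t)_{0\le t<T}$, closed in space-time, such that $1-\chi_{A_t}$ is a supersolution of (3.1). A closed set $S$ is *stable* if the constant family $A_t=S$ is a subflow.

For closed $S$, let $[S]_r$ be the union of $S$ with all components of its complement of diameter at most $r$. The arrival time up to such islands is
$$\mathcal T_r(x,S)=\inf\{t\ge0:x\in[\mathscr R_t(S)]_r\}.$$
For continuous $\bar v>0$, let $\bar{\mathcal T}(x,S)$ be the arrival time of the level-set flow of (1.2). It is Lipschitz and comparable to $\operatorname{dist}(x,S)$. Outside $S$ it solves $\bar v(D\bar{\mathcal T}/|D\bar{\mathcal T}|)\,|D\bar{\mathcal T}|=1$.

### 3.2. Sources

Fix $C_F\ge1$. Let $\Omega$ be the set of functions on $\mathbb R^d\times\mathbb S^{d-1}$ whose supremum norm and Lipschitz constant are at most $C_F$.

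A *source* is a nonempty compact set $K$. To obtain an advancing front from it, we raise the forcing nearby. With $F^*=C_F+d$, put
$$F_K=F+\big(1\wedge(4-\operatorname{dist}(\cdot,K))_+\big)(F^*-F),$$
$$S^K_t=\mathscr R_t^{F_K}(K+\bar B_1),\qquad m_K(x)=\inf\{t\ge0:x\in S^K_t\}\in[0,\infty].$$
Then $F_K\ge F$, and $F_K$ increases with $K$. It equals $F^*$ on $K+\bar B_3$ and $F$ outside $K+B_4$.

### 3.3. Assumptions on the probability distribution

Let $\mathcal F(U)$ be the $\sigma$-algebra on $\Omega$ generated by the values of $F$ over $U$. We consider a probability measure $\mathbb P$ with the following properties.

**(P1)** $\mathbb P$ is invariant under translations of $\mathbb R^d$.

**(P2)** $\mathcal F(U)$ and $\mathcal F(U')$ are independent if $\operatorname{dist}(U,U')\ge1$.

**(P□)** There are $L\ge4$, an integer $N\ge4$, numbers $\tau,M>0$, and an event $E\in\mathcal F(Q_{NL})$ with $\mathbb P[E]\ge1-p_0$, such that almost every $F\in E$ satisfies the following.

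- **(B1)** There is a stable set $Z\subset Q_L$, called a *seed*, with $Q_{3L}\subset[\mathscr R_\tau(Z)]_M$.
- **(B2)** Let $K$ be a source with $\operatorname{dist}(K,Q_{NL})\ge4$ and $t=\min_{Q_L}m_K<\infty$. If $t\le\min_{Q_{3L}}m_K+2\tau$, then $Q_L\subset[S^K_{t+M}]_M$.

The number $p_0=p_0(d,N)>0$ is fixed in Section 7.1. Any other finite range in (P2) is reduced to one by scaling. Constants $c,C>0$ depend, locally uniformly, on the data $(d,C_F,L,N,\tau,M)$.

## 4. Main Result and the Strategy for the Proof

### 4.1. The main result

**Theorem 4.1.** *Assume (P1), (P2) and (P□). There are constants $C,C'$ and a function $\bar v:\mathbb S^{d-1}\to[C^{-1},C]$ with*
$$|\bar v(e)-\bar v(e')|\le C|e-e'|^{1/2}$$
*and the following property. Let $R\ge C$, $\log R\le h\le\sqrt R$ and $r=C'h$. Then on an event of probability at least $1-e^{-h}$, for all $x\in Q_R$:*

*(a) every nonempty compact $r$-fat set $S\subset Q_R$ satisfies*
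$$|\mathcal T_r(x,S)-\bar{\mathcal T}(x,S)|\le CR^{7/8}h^{1/4};$$

*(b) every $e\in\mathbb S^{d-1}$ satisfies*
$$\Big|\mathcal T_r(x,\mathbb H_e)-\frac{(x\cdot e)_+}{\bar v(e)}\Big|\le Ch\Big(1+\sqrt{(x\cdot e)_+}\Big).$$

*Moreover, if $F+\xi$ also satisfies the assumptions for some $\xi\in\mathbb R$, then its effective speed differs from $\bar v$ by at most $C|\xi|^\gamma$. Here $C$ and $\gamma>0$ depend on the data of both fields.*

Theorem 1.1 follows by taking $R=2^k$ and $h=\log R$ and applying the Borel–Cantelli lemma.

### 4.2. Strategy of the proof

The main difficulty is to bound the speed at which perturbations travel along the front. A thin gap between two nearly stationary sheets can close arbitrarily fast. In [AC18] this is controlled by a uniform Lipschitz bound, which obstacles destroy. In [FI25] the comparison is made with a slightly different force, which leads to the exceptional set of forces.

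We work at a fixed force. First we prove the deterministic estimate
$$|Dm_K(x)|\le\exp\Big(C\big(1+m_K(x)-\min_{\bar B_3(x)}m_K\big)\Big)$$
away from the source. Thus the front can be very slow only where it has been present for a long time. The criterion bounds this waiting time outside a sparse random set $\mathcal D$.

We then localize the comparison principle with a penalty that grows linearly but is locally constant deep inside $\mathcal D$. Its gradient acts only where the arrival time is uniformly Lipschitz. As a result, perturbations travel at speed $O(\eta^{-2})$ if a relative delay $\eta$ is allowed.

## 5. Preliminaries

We use the following standard facts, see [Gig06] and [FI25, Section 5 and Appendix A].

- **(V1)** $(\mathscr R_t)$ is a semigroup. The family $\mathscr R_t(S)$ is a subflow and contains every subflow starting inside $S$. In particular, it is monotone in $S$ and in $F$.
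- **(V2)** A closed union of stable sets is stable. The evolution of a stable set increases in time and remains stable.
- **(V3)** $\mathscr R_t(S)\subset S+\bar B_{C(1+t)}$.
- **(V4)** Solutions of (3.1) with bounded $1$-Lipschitz data are $e^{Ct}$-Lipschitz in space. They depend continuously on $F$ for locally uniform convergence.

### 5.1. A local comparison lemma

**Lemma 5.1.** *Let $B$ be stable for $F'$, let $(A_t)_{t<T}$ be a subflow for $F$, and let $W$ be open. Assume that $F\le F'$ over $W$, that $A_0\cap W=\emptyset$, and that $A_t\cap\partial W\subset B$ for all $t$. Then $A_t\cap W\subset\mathscr R^{F'}_t(B)$ for all $t$.*

*In particular, if $A\subset[B]_r$ is closed and $F\le F'$ outside $[B]_r$, then*
$$[\mathscr R_t^F(A)]_r\subset[\mathscr R_t^{F'}(B)]_r.\tag{5.1}$$

*Proof.* The family $\mathscr R_t^{F'}(B)\cup(A_t\cap\bar W)$ is closed and starts at $B$. At a point of $\mathscr R_t^{F'}(B)$, every test function for the union is also one for $\mathscr R_t^{F'}(B)$. Any other point of the union lies in $W$, and near it the union equals $A_t$. So the union is a subflow for $F'$, and (V1) applies.

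For (5.1), take $W=\mathbb R^d\setminus[B]_r$. A component of $\mathbb R^d\setminus\mathscr R_t^{F'}(B)$ of diameter greater than $r$ lies in $W$. It therefore misses $\mathscr R_t^F(A)$, and hence also $[\mathscr R_t^F(A)]_r$. ∎

### 5.2. Arrival times from sources

**Lemma 5.2.** *Let $K$ be a source, $m=m_K$ and $T>0$.*

*(a) The function $m\wedge T$ is Lipschitz, depends continuously on $F$, and satisfies $\mathcal L_{F_K}[m\wedge T]\le1$. We have $S^K_t=\{m\le t\}$. On $\{0<m<\infty\}$, the function $m$ solves $\mathcal L_{F_K}[m]=1$ and has no local minimum.*

*(b) If $F'=F$ over an open set $W\supset S^K_t$, then $F'$ produces the same sets $S^K_s$ for $s\le t$.*

*Proof.* (a) Let $u$ solve (3.1) with forcing $F_K$ and data $1\wedge\operatorname{dist}(\cdot,K+\bar B_1)$. Since $F^*\ge d$, comparison with expanding balls gives $K+\bar B_{1+s}\subset S_s^K$ for $s<1$. Hence $\{u(\cdot,t)\le s\}\subset S^K_{t+s}$. With (V4), this gives the Lipschitz bound and the continuous dependence.

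Monotonicity and closedness give $S^K_t=\{m\le t\}$. By the semigroup property, $(m-t)_+\wedge T$ solves (3.1) with forcing $F_K$. This yields the equation for $m$, and testing it with a constant excludes local minima. The inequality for $m\wedge T$ follows by approximation, because $\mathcal L[\omega(m)]=\omega'(m)\mathcal L[m]$ for smooth increasing $\omega$. At zeros of $m$ it is trivial.

(b) Let $m'$ be the arrival time for $F'$, and $t'=\min_{\mathbb R^d\setminus W}m'>0$. For $s<t'$, the sets $\{m'\le s\}$ form a subflow for $F_K$, so they lie in $S^K_s$. If $t'\le t$, the absence of local minima gives $\{m'\le t'\}=\overline{\{m'<t'\}}\subset S^K_t\subset W$, which is impossible. So $t'>t$. The reverse inclusion follows by symmetry. ∎

Given $r>0$, define the *filled arrival time* $\hat m_K(x)=\inf\{t:x\in[S^K_t]_r\}$. Equivalently, $\hat m_K(x)$ is the supremum of $\min_\gamma m_K$ over paths $\gamma$ that start at $x$ and have diameter greater than $r$. In particular,
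$$\min_{\bar B_r(x)}m_K\le\hat m_K(x)\le m_K(x).\tag{5.2}$$
By (5.1), any two sources satisfy
$$\hat m_K\le\sup_{K'+\bar B_4}\hat m_K+\hat m_{K'}.\tag{5.3}$$

**Lemma 5.3.** *If $m_K\wedge T$ is $\Lambda$-Lipschitz on a convex set, then so is $\hat m_K\wedge T$. Moreover, $\mathcal L_{F_K}[\hat m_K\wedge T]\le1$ in $\mathbb R^d$.*

*Proof.* We drop the index $K$. Adding a segment to a path shows that $\hat m(y)\ge\hat m(x)\wedge\min_{[x,y]}m$. Since $m\ge\hat m$, the first claim follows.

For the second claim, let $c_n=\lceil n(\hat m\wedge T)\rceil/n$ and $m_n=m\wedge c_n$. Then $m_n\to\hat m\wedge T$ uniformly. Fix $x$ and put $c=c_n(x)$. Near $x$ we have $m\wedge c\le m_n\le m$. If $m(x)>c$, then either $T\le c$, or $x$ lies in a component of $\{m>c\}$ of diameter at most $r$. In both cases $m_n=m\wedge c$ near $x$.

Thus $m_n$ is always continuous at $x$, and the subsolution $m\wedge c$ touches it from below there. So each $m_n$ is a subsolution, and so is the limit. ∎

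## 6. An interior gradient estimate for arrival times

This section is deterministic. We write $c_d,C_d$ for constants that depend only on $d$.

**Proposition 6.1.** *Let $K$ be a source, let $U$ be bounded, open and convex, and let $0\le t_0\le t_1$. Assume that $m_K>t_0$ on $\bar U+\bar B_{2r}$. Then $m_K\wedge t_1$ is $\Lambda$-Lipschitz on $\bar U$ in each of the following cases.*

*(a) $r=1$ and $\Lambda=\exp\big(C(1+t_1-t_0)\big)$.*

*(b) $F_K$ equals a constant $F_0\ge1/r$ over $U+B_{2r}$, and*
$$\Lambda=F_0^{-1}\exp\Big(C_d\big(1+e^{-c_dF_0r}F_0^2(t_1-t_0)\big)\Big).$$

*Proof.* **Step 1: A monotone smooth approximation.** Let $\chi$ be a smooth cutoff with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$. Let $G=G_\epsilon$ be the mollification, at a small scale $\epsilon$, of
$$(x,p)\mapsto\chi(|p|)F_K(x,p/|p|)+(1-\chi(|p|))\max_\nu F_K(x,\nu)_+ .$$
Then $G$ is bounded and Lipschitz uniformly in $\epsilon$, $G(x,0)\ge0$, and $G=F^*$ over $K+B_{5/2}$. In case (b), $G=F_0$ over $\bar U+\bar B_r$. Consider
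$$\partial_tu^\epsilon=W\Big(\operatorname{div}\frac{Du^\epsilon}W-G\Big(x,\frac{Du^\epsilon}W\Big)\Big),\qquad W=\sqrt{\epsilon^2+|Du^\epsilon|^2},\tag{6.1}$$
with the $1$-Lipschitz initial data
$$u_0^\epsilon(x)=1\wedge\min_{|y-x|\le1}\Big(\operatorname{dist}(y,K)-\epsilon\sqrt{1-|x-y|^2}\Big).$$
The maximum principle gives $|Du^\epsilon|\le Ce^{Ct}$. As in [ES91, Section 4], a solution exists, is smooth for $t>0$, and converges locally uniformly to the function $u$ from the proof of Lemma 5.2.

The epigraph of $u_0^\epsilon/\epsilon$ is the union of a horizontal half-space and of unit balls in $\mathbb R^{d+1}$. Where $u_0^\epsilon<1$ we have $G=F^*>d$, and everywhere $G(x,0)\ge0$. Hence $u_0^\epsilon$ is a stationary viscosity supersolution of (6.1), and it is strict on $K$. Comparison and the strong maximum principle give $\partial_tu^\epsilon<0$ for $t>0$.

**Step 2: The moving graphs.** Let $\Gamma_t\subset\mathbb R^{d+1}$ be the graph of $u^\epsilon(\cdot,t)/\epsilon$. Denote its area measure by $\mu_t$, its normal by $n=(n',n_{d+1})=(Du^\epsilon,-\epsilon)/W$, and its second fundamental form by $\mathrm{II}$. With $\kappa=\operatorname{div}n$, its normal speed is
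$$V=-\partial_tu^\epsilon/W=G(x,n')-\kappa>0.$$
Extend $n$ constantly in the vertical direction. Since $\operatorname{div}n\le G$, the divergence theorem on the part of the epigraph inside a ball $B\subset\mathbb R^{d+1}$ gives
$$\mu_t(B)\le|B|\sup_B|G|+|\partial B|.\tag{6.2}$$

From now on, $\partial_t$ is the derivative along normal trajectories, and $\nabla,\Delta$ are taken on $\Gamma_t$. The identities $\partial_t\kappa=-\Delta V-|\mathrm{II}|^2V$ and $\partial_tn=-\nabla V$ give
$$(\partial_t-\Delta)V=|\mathrm{II}|^2V+V\,D_xG\cdot n'-D_pG\cdot(\nabla V)' .$$
For $\delta\in(0,1]$, let $g=(\log(\delta/V))_+$. Then $gV\le\delta$ and, in the weak sense,
$$(\partial_t-\Delta)g\le\mathbf 1_{\{g>0\}}\Big(C_G-|\mathrm{II}|^2-\tfrac12|\nabla g|^2\Big),\qquad C_G=|D_xG|+\tfrac12|D_pG|^2.\tag{6.3}$$

**Step 3: An integral bound.** Let $X\in U\times\mathbb R$ satisfy $\bar B_r(X)\cap\Gamma_{t_0}=\emptyset$. In case (b), rescale space by $F_0$ and time by $F_0^2$. Then $G=1$ on $B_r(X)$ and $r\ge1$, and all constants in Steps 3 and 4 are dimensional.

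Let $\zeta\ge0$ be Lipschitz and supported in $\bar B_r(X)$. We use $\partial_t\mu_t=V\kappa\mu_t$ and $\partial_t\zeta=V\partial_n\zeta$, integrate by parts, and absorb the cross term into $\frac12\zeta^2|\nabla g|^2$. This gives
$$\frac d{dt}\int g\zeta^2\,d\mu_t\le\int_{\{g>0\}}\Big(3|D\zeta|^2+\big(C_G-|\mathrm{II}|^2+\delta+\delta|\kappa|\big)\zeta^2\Big)d\mu_t .$$
On $\{g>0\}$ we have $V<1$, so $\kappa$ is bounded. The integral on the left vanishes at time $t_0$.

In case (a), take $\delta=1$ and a cutoff with $\zeta=1$ on $B_{1/2}(X)$. By (6.2), the right side is at most $C$.

In case (b), take $\delta=1/(16d)$, $\lambda^2=1/(48d)$ and $\zeta=(e^{-\lambda|\cdot-X|}-e^{-\lambda r})_+$. On $\{g>0\}$ we have $\frac12\le\kappa\le1$, so $|\mathrm{II}|^2\ge1/(4d)$. Also $3|D\zeta|^2\le6\lambda^2(\zeta^2+e^{-2\lambda r})$. Hence the right side is at most $C_dr^{d+1}e^{-2\lambda r}$.

We conclude that, for $t\in[t_0,t_1]$,
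$$\int_{B_{1/2}(X)}g\,d\mu_t\le I:=\begin{cases}C(t_1-t_0)&\text{in case (a)},\\ C_de^{-\lambda r}(t_1-t_0)&\text{in case (b)}.\end{cases}\tag{6.4}$$

**Step 4: A pointwise bound.** Suppose in addition that $X\in\Gamma_t$ with $t\in(t_0,t_1]$. Let $\zeta$ now be a smooth cutoff that equals one on $B_{1/4}(X)$ and is supported in $B_{1/2}(X)$. The function
$$(\partial_s-\Delta)\zeta^2=G\,\partial_n\zeta^2-\operatorname{tr}_{T\Gamma_s}D^2\zeta^2$$
is bounded and vanishes on $B_{1/4}(X)$. So (6.3) implies
$$(\partial_s-\Delta)(g\zeta^2)\le\omega:=C\mathbf 1_{B_{1/2}(X)}+Cg\mathbf 1_{B_{1/2}(X)\setminus B_{1/4}(X)}.$$

Let $\Phi(Y,s)=(4\pi(t-s))^{-d/2}e^{-|Y-X|^2/4(t-s)}$ and $w=\kappa+\partial_n\log\Phi$. Huisken's computation [Hui90], with the additional normal velocity $G$, gives
$$\frac d{ds}\int g\zeta^2\Phi\,d\mu_s\le\int\big(\omega+(Gw-w^2)g\zeta^2\big)\Phi\,d\mu_s\le\int\big(\omega+\tfrac14G^2g\zeta^2\big)\Phi\,d\mu_s .$$
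By (6.2), $\int_{B_{1/2}(X)}\Phi\,d\mu_s\le C$. Outside $B_{1/4}(X)$ we have $\Phi\le C$. Hence $\int\omega\Phi\,d\mu_s\le C(1+I)$ by (6.4).

Integrate from $\max\{t_0,t-1\}$ to $t$. The initial term is either zero or at most $CI$. Therefore $g(X,t)\le C(1+I)$. In the original units, this says $V(X,t)\ge1/\Lambda$.

**Step 5: Passage to the limit.** By assumption, $u(\cdot,t_0)\ge3\sigma$ on $\bar U+\bar B_{2r}$ for some $\sigma>0$. For small $\epsilon$, the condition of Step 3 then holds for every $X\in U\times(-\infty,\sigma/\epsilon]$. Thus
$$|Du^\epsilon|\le-\Lambda\,\partial_tu^\epsilon\quad\text{on }\{u^\epsilon\le\sigma\}\cap(U\times[t_0,t_1]),$$
where $\partial_t$ is again the partial derivative. So $u^\epsilon\wedge\sigma$ does not increase along segments in $U$ traversed at speed $1/\Lambda$, and the same holds for $u\wedge\sigma$. Hence $m_K(y)\wedge t_1\le m_K(x)+\Lambda|x-y|$ for $x,y\in U$. ∎

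## 7. Lifting the box criterion to larger scales

### 7.1. The geometry of bad cells

Tile $\mathbb R^d$ by the cells $\Box_z=Q_L(2Lz)$, $z\in\mathbb Z^d$. A site $z$ is *good* if $F(2Lz+\cdot,\cdot)\in E$, and *bad* otherwise. We discard the null set on which (B1) or (B2) fails at some good site.

Distances between sites are measured in the maximum norm, and sites at distance one are adjacent. An *animal* is a finite connected set of sites. A *cluster* is a connected component of the set of bad sites.

Let $\beta=(2\cdot3^d+3)^{-1}$. Let $\mathcal G=\mathcal G(R,h)$ be the event that, in every animal which meets $Q_{R^2}$ and has at least $h$ sites, the proportion of bad sites is less than $\beta/6$.

At most $C_d^n$ animals of size $n$ contain a given site. By (P2), any $k$ given sites are all bad with probability at most $p_0^{k/(N+1)^d}$. We can therefore fix $p_0(d,N)$ so that an animal of size $n$ through a given site with a bad proportion of at least $\beta/6$ exists with probability at most $e^{-3n}$. Then
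$$\mathbb P[\mathcal G^c]\le CR^{2d}e^{-3h}.\tag{7.1}$$

We call $(R,h)$ *admissible* if $R\ge C$ and $C\log R\le h\le R$ for a sufficiently large constant $C$. From now on we fill islands at the scale $r_h=C_0h$, where $C_0\ge M+6\sqrt d\,L$, and we write $[S]=[S]_{r_h}$. A source is *thick* if it is $r_h$-fat.

In the rest of this section we work on $\mathcal G$. The sites named in the statements are at distance $O(R)$ from the origin, so they lie in $Q_{R^2}$.

Call an animal *dense* if its proportion of bad sites is at least $\beta$. Let $\mathcal D$ be the union of all dense animals, and let $\ell(z)=\operatorname{dist}(z,\mathbb Z^d\setminus\mathcal D)$.

**Lemma 7.1.** *If a path from $z$ to $z'$ has $k$ sites outside $\mathcal D$, then $|z-z'|_\infty\le\max\{h,6k\}$. In particular, $\ell(z)\le h+1$.*

*Proof.* Cover each site of the path by a dense animal or, if the site is outside $\mathcal D$, by a singleton. Select a disjoint subfamily $(A_i)$ greedily in order of decreasing size. Every site of the path is within distance $|A_i|-1$ of some $A_i$.

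Follow the path and erase loops. This gives a chain of distinct $A_i$ in which consecutive members $A_i,A_j$ are at distance less than $|A_i|+|A_j|$. Join them to each other and to $z,z'$ by shortest paths. We obtain an animal of size $n\le3(k+\Sigma)$, where $\Sigma$ is the total size of the dense members of the chain. It has at least $\beta\Sigma$ bad sites. If $n\ge h$, then $\Sigma<n/6$ on $\mathcal G$, and so $n\le6k$. ∎

The *hull* of a compact set is the complement of the unbounded component of its complement. The hull of a cluster $A$ is the hull of the union of its cells. A site whose cell lies in this hull is within distance $|A|$ of $A$. Joining $A$ to such a site, or to the origin, shows that on $\mathcal G$:

- all clusters are finite, and each cell lies in finitely many hulls;
- if the hull of $A$ comes within distance $O(R)$ of the origin, then $|A|<h$, so the hull has diameter at most $r_h$.

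Hulls of distinct clusters are nested or disjoint. Call a site *free* if its cell lies in no hull. Free sites are good.

Let $\partial A$ be the set of sites whose cells meet the hull of $A$ but are not contained in it. These sites are good and adjacent to $A$, so $|\partial A|\le3^d|A|$. The boundary of the hull is connected, by unicoherence of $\mathbb R^d$, and hence $\partial A$ is connected.

If the hull of $A$ is maximal, then all sites of $\partial A$ are free, since a hull containing one of their cells would strictly contain that of $A$. Consequently, every closed ball of radius $r_h$ at distance $O(R)$ from the origin contains a free cell.

### 7.2. Propagation of the bulk

Let $(S_t)$ be the evolution of a stable set under a forcing $F'\ge F$. Put $b(z)=\inf\{t:\Box_z\subset[S_t]\}$. By (B1) and (5.1),
$$b(z)\le b(z')+\tau\quad\text{if $z'$ is good and adjacent to $z$}.\tag{7.2}$$
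Walking along $\partial A$ gives
$$b(z)\le b(z')+3^d|A|\tau\quad\text{for }z,z'\in\partial A.\tag{7.3}$$
If $|A|<h$, then (7.3) also holds when $\Box_z$ lies in the hull of $A$. Indeed, a connected set of diameter greater than $r_h$ which meets the hull must meet its boundary.

**Lemma 7.2.** *If $z'$ is free, then $b(z)\le b(z')+C(|z-z'|+h)$.*

*Proof.* Follow a shortest path $\pi$ from $z'$ to $z$, using (7.2) between free sites. When $\pi$ is about to enter the maximal hull of a cluster $A$, the current site is in $\partial A$. Use (7.3) to jump to $z$ if $\Box_z$ lies in that hull. Otherwise, jump to the site following the last visit of $\pi$ to the hull.

The clusters used are distinct and form an animal together with $\pi$. On $\mathcal G$, their total size is therefore at most $h+|\pi|$. ∎

### 7.3. Regularity of filled arrival times

**Proposition 7.3.** *On $\mathcal G$, the following hold for all thick sources $K,K'\subset Q_R$ and all $x,y\in Q_{2R}$.*

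*(a) $|\hat m_K(x)-\hat m_K(y)|\le C(|x-y|+h)$.*

*(b) $|\hat m_K(x)-\hat m_{K'}(x)|\le C(d_H(K,K')+h)$, where $d_H$ is the Hausdorff distance.*

*(c) $\hat m_K(x)\le\mathcal T_{r_h}(x,K)\le\hat m_K(x)+Ch$.*

*(d) If $x\in\Box_z$ and $\operatorname{dist}(x,K)\ge Ch$, then $\hat m_K$ is Lipschitz on $\bar B_1(x)$ with constant $e^{C(1+\ell(z))}$.*

*Proof.* Let $a(z)=\min_{\Box_z}m_K$, and let $b$ be as above for the flow $S^K_t$. We bound the delay $b-a$ by tracing the front backwards.

Call a site *near* if its cell is within distance $C_1h$ of $K$. Choose $C_1$ so large that at every other site (B2) applies, and no hull touching the cell meets $K+\bar B_1$. Since $K$ is thick, Lemma 7.2 gives $b\le C_2h$ at near sites.

**Step 1: A backward chain.** Fix a site $z$ which is not near and has $a(z)<\infty$. If $z$ is free, put $z_0=z$. Otherwise $\Box_z$ lies in the maximal hull of a cluster $A_0$, and we let $z_0$ minimize $a$ on $\partial A_0$. Then $a(z_0)\le a(z)$, because $m_K$ has no local minimum in the hull.

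Given the free site $z_j$, stop if it is near or if $b(z_j)\le a(z_j)+M$. Otherwise, (B2) provides a neighbor $z'$ with $a(z')<a(z_j)-2\tau$. If $z'$ is free, put $z_{j+1}=z'$. If not, $\Box_{z'}$ lies in the maximal hull of a cluster $A$ with $z_j\in\partial A$, and we let $z_{j+1}$ minimize $a$ on $\partial A$.

At every step $a$ drops by more than $2\tau$. So the chain stops at some $z_k$, and no site or cluster is used twice. Let $n$ be the total size of the clusters used, including $A_0$. Let $b^+$ be the maximum of $b$ over $z$, its neighbors and $z_0$. Then (7.2) and (7.3) give
$$b^+-a(z)\le b(z_k)-a(z_k)+\tau-k\tau+3^dn\tau.$$

**Step 2: Counting.** The chain, the clusters and, if $z$ is not free, a shortest path from $z$ to $A_0$ form an animal $\mathcal A\ni z$. It has at most $k+1+2n$ sites, of which at least $n$ are bad.

If $k<2\cdot3^dn$, then $\mathcal A$ remains dense after any $n$ sites are attached to it, so $\ell(z)>n$. Otherwise $3^dn\le k/2$. In both cases
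$$b^+-a(z)\le b(z_k)-a(z_k)+\tau-\tfrac12k\tau+3^d\tau\,\ell(z).\tag{7.4}$$
By the stopping rule and Lemma 7.1, it follows that $b^+\le a(z)+Ch$.

Now let $\operatorname{dist}(\Box_z,K)\ge C_3h$ with $C_3$ large. If $z_k$ is near, then $|\mathcal A|$ is at least a large multiple of $h$. On $\mathcal G$ we have $n<\beta|\mathcal A|/6$, so $k+1\ge|\mathcal A|/2$ and $\frac12k\tau\ge C_2h\ge b(z_k)$. If $z_k$ is not near, then $b(z_k)-a(z_k)\le M$. In either case, (7.4) gives
$$b^+\le a(z)+C(1+\ell(z)).\tag{7.5}$$

**Step 3: Conclusion.** Let $y\in\Box_z$. Apply Lemma 7.2 starting from $z_0$ or, if $z$ is near, from a free cell in $K$ at distance $O(h)$. This gives $\hat m_K(x)\le m_K(y)+C(|x-y|+h)$. With (5.2) we obtain (a). Part (b) follows from (a) and (5.3).

The first inequality in (c) is (V1). For the second, let $Z$ be the union of the seeds of the free cells contained in $K$. It is stable. Applying (B1) and Lemma 7.2 to its evolution gives $K+\bar B_4\subset[\mathscr R_{Ch}(Z)]$. By (5.1),
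$$[S^K_t]\subset[\mathscr R_{t+Ch}(Z)]\subset[\mathscr R_{t+Ch}(K)].$$

For (d), let $t_1=\max_{\bar B_1(x)}\hat m_K$. Applying (7.5) at $z$ and its neighbors gives $m_K\ge t_1-C(1+\ell(z))$ on $\bar B_3(x)$. Also $m_K>0$ there. Proposition 6.1(a) and Lemma 5.3 now give the claim. ∎

## 8. Finite speed of propagation along the front

**Proposition 8.1.** *Let $(R,h)$ be admissible and let $F\in\mathcal G(R,h)$. Let $K,K'\subset Q_R$ be thick sources, let $U\subset Q_R\setminus(K\cup K')$ be open, and let $T\ge0$ and $0<\eta\le\frac12$. Then the function $\mathcal E=(1-\eta)(\hat m_K\wedge T)-\hat m_{K'}$ satisfies*
$$\mathcal E(x_0)\le\max_{y\in\partial U}\big(\mathcal E(y)-c\eta^2|y-x_0|\big)+Ch\qquad\text{for all }x_0\in U.\tag{8.1}$$
*The same holds if $\hat m_{K'}$ is computed for a second field $F'$, provided it satisfies Proposition 7.3(a) and $\|F-F'\|_\infty\le\eta e^{-Ch}$.*

*Proof.* **Step 1: Reductions and weights.** By Proposition 7.3(a), moving a point by $O(h)$ changes $\mathcal E$ by $O(h)$. So (8.1) is trivial if $x_0$ is within distance $O(h)$ of $\partial U$. Otherwise, we may remove a boundary layer of width $Ch$ from $U$, so that Proposition 7.3(d) applies on $\bar U+\bar B_1$.

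By (5.2), we may also move $x_0$ by at most $r_h$ to a point where $m_{K'}$ does not exceed the old value $\hat m_{K'}(x_0)$. It then suffices to bound $f(x_0)-w(x_0)$ by the right side of (8.1), where
$$f=(1-\eta)(\hat m_K\wedge T),\qquad w=m_{K'}.$$
These functions satisfy $\mathcal L_F[f]\le1-\eta$ and, where $w$ is finite, $\mathcal L_F[w]\ge1$.

Let $\vartheta(z)$ be the least number of sites outside $\mathcal D$ on a path from the cell of $x_0$ to $z$. Extend $\vartheta$ and $\ell$ as constants on cells and mollify them at scale one. Call the results $\theta$ and $\tilde\ell$. Put $\psi=C_4(1+\tilde\ell)$ and $\delta=c_4\eta$, with $C_4$ large and then $c_4$ small. These functions have four properties.

- The first and second derivatives of $\theta$ and $\psi$ are bounded, since $\vartheta$ and $\ell$ change by at most one between adjacent sites.
- We have $\theta(x_0)\le2$ and, by Lemma 7.1, $\theta(y)\ge c|y-x_0|-Ch$.
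- We have $\psi\le C$ wherever $D\theta\ne0$, since $\vartheta$ takes equal values at adjacent sites of $\mathcal D$.
- For $x\in\bar U+\bar B_1$, the function $f-\delta^2\theta$ is $\frac12e^{\psi(x)}$-Lipschitz on $\bar B_1(x)$, by Proposition 7.3(d).

**Step 2: Doubling the variables.** Let $(x,y)$ maximize
$$f(x)-\delta^2\theta(x)-w(y)-\delta(s-1)_+^3,\qquad s=\delta^{-1}e^{\psi(x)}|x-y|,$$
over $y\in\bar U$ and $|x-y|\le1$. Comparison with $(y,y)$ gives $(s-1)_+^3\le s/2$. Hence $s\le2$ and $\varrho:=|x-y|\le2\delta$.

If $y\in\partial U$, comparison with $(x_0,x_0)$ gives
$$f(x_0)-w(x_0)\le f(y)-w(y)-\delta^2\theta(y)+C.$$
Since $w\ge\hat m_{K'}$, this is the desired bound. It remains to exclude $y\in U$.

**Step 3: No interior maximum.** Suppose that $y\in U$. If $s\le1$, the penalty vanishes to second order, and the inequality for $w$ reads $0\ge1$. So $s>1$. Put $\lambda=3\delta s(s-1)^2\le6\delta$. The gradients of the test functions for $w$ and $f$ are
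$$q=\lambda\frac{x-y}{\varrho^2},\qquad p=q+\lambda D\psi(x)+\delta^2D\theta(x).$$

Testing $w$ with $x$ frozen gives $1\le(d-1)|q|/\varrho+C|q|$, so $|q|\ge c\varrho$. If $D\theta(x)\ne0$, then $\varrho\ge\delta e^{-\psi(x)}\ge c\delta$, and hence $\delta^2\le C\varrho|q|$. Since $\lambda=\varrho|q|$, in all cases
$$|p-q|\le C\varrho|q|\le C\delta.\tag{8.2}$$
In particular $p\ne0$. Moreover, there are orthonormal bases $(\xi_i)$ of $p^\perp$ and $(\xi_i')$ of $q^\perp$ with $|\xi_i-\xi_i'|\le C\varrho$.

The first two derivatives of $\log s=\psi(x)+\log|x-y|-\log\delta$ in the direction $(\xi_i,\xi_i')$ are therefore bounded. So the second derivative of $\delta(s-1)^3+\delta^2\theta(x)$ in that direction is at most $C\delta$.

The theorem of sums [CIL92, Theorem 3.2] provides $(p,X)\in\bar J^{2,+}f(x)$ and $(q,Y)\in\bar J^{2,-}w(y)$ with $X\xi_i\cdot\xi_i-Y\xi_i'\cdot\xi_i'\le C\delta$ for every $i$. Subtracting the two viscosity inequalities and using (8.2), we obtain
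$$\eta\le\sum_i\big(X\xi_i\cdot\xi_i-Y\xi_i'\cdot\xi_i'\big)+C\big(\varrho|q|+|p-q|\big)\le C\delta.$$
This is false for small $c_4$.

For two fields, the right side gains the term $\|F-F'\|_\infty|q|$. By Lemma 7.1, $|q|\le6e^{\psi(x)}\le e^{Ch}$. So this term is at most $\eta/2$ if the constant in the hypothesis is large enough. ∎

## 9. Establishing the effective motion

### 9.1. Fluctuations

**Proposition 9.1.** *Let $(R,h)$ be admissible, let $K\subset Q_R$ be a deterministic thick source, and let $x\in Q_R$. There is a number $\bar Y$ with*
$$\mathbb P\Big[|\hat m_K(x)-\bar Y|>Ch\sqrt{\operatorname{dist}(x,K)+h}\Big]\le e^{-h}.$$

*Proof.* Let $\mathcal G=\mathcal G(CR,h)$, so that $\mathbb P[\mathcal G^c]\le e^{-2h}$. Choose $T=C(\operatorname{dist}(x,K)+h)$ such that $Y=\hat m_K(x)\wedge T$ equals $\hat m_K(x)$ on $\mathcal G$. For $0\le k\le n=\lceil T/h\rceil$, put
$$J_k=\{j\in\mathbb Z^d:Q_1(j)\cap S^K_{kh}\ne\emptyset\},\qquad K_k=J_k+\bar B_{r_h},\qquad\mathcal F_k=\sigma(J_0,\dots,J_k,\,Y\wedge kh).$$
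The martingale $Y_k=\mathbb E[Y|\mathcal F_k]$ runs from $\bar Y=\mathbb EY$ to $Y$. By (V3), $K_k\subset Q_{CR}$ and $d_H(K_k,K_{k+1})\le Ch$.

Fix a finite set $J$. By Lemma 5.2(b), every event of $\mathcal F_k$ contained in $\{J_k=J\}$ is determined by the field over $J+Q_1$. It is Borel by Lemma 5.2(a), and $\Omega$ is compact metrizable, so it belongs to $\mathcal F(J+Q_1)$. The flow from the source $J+\bar B_{r_h}$ depends only on the field at distance at least three from $J+Q_1$. Hence (P2) gives
$$\mathbb E[\hat m_{K_k}(x)\wedge T\,|\,\mathcal F_k]=g(K_k),\qquad\text{where }g(K')=\mathbb E[\hat m_{K'}(x)\wedge T].$$

By (V1), $\hat m_{K_k}\le(\hat m_K-kh)_+$. On $\mathcal G$, Proposition 7.3(a) and (5.3) give $\hat m_K\le kh+Ch+\hat m_{K_k}$. Therefore
$$|Y_k-Y\wedge kh-g(K_k)|\le Ch+T\,\mathbb P[\mathcal G^c|\mathcal F_k].$$
Proposition 7.3(b) gives $|g(K_{k+1})-g(K_k)|\le Ch$. By Doob's inequality, $\max_k\mathbb P[\mathcal G^c|\mathcal F_k]\le1/T$ outside an event of probability $Te^{-2h}$. Outside this event, all increments of $(Y_k)$ are bounded by $Ch$.

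Replace each increment by zero when it exceeds this bound, and recenter it conditionally. This changes the sum by at most $2nT^2e^{-2h}$ in $L^1$. By Azuma's inequality, the modified sum exceeds $Ch\sqrt T$ in absolute value with probability at most $2e^{-2h}$. Markov's inequality and $h\ge C\log R$ complete the proof. ∎

### 9.2. Flat fronts

The set $P_e(\varrho)=(\mathbb H_e\cap\bar B_\varrho)-\varrho e+\bar B_\varrho$ is $\varrho$-fat. It lies in $\mathbb H_e\cap\bar B_{3\varrho}$ and agrees with $\mathbb H_e$ in $B_\varrho$.

**Proposition 9.2.** *There is a function $\mu:\mathbb S^{d-1}\to[c,C]$ such that $\bar v=1/\mu$ has both continuity properties stated in Theorem 4.1. For admissible $(R,h)$, there is an event contained in $\mathcal G(R^5,h)$, of probability at least $1-e^{-h/2}$, on which*
$$|\hat m_K(x)-\mu(e)t|\le Ch(1+\sqrt t),\qquad t=((x-y)\cdot e)_+.$$
*This holds for all $e$, all $x,y\in Q_R$, and all thick $K\subset Q_{R^5}$ that agree with $y+\mathbb H_e$ in $B_{R^4}(y)$.*

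*Proof.* Let $\phi_e(t)$ be a median of $\min_{\bar B_{\sqrt t}(te)}m_{P_e(t^3)}$. In each use of (8.1) below, we take $T=Ct$ so large that the truncation is inactive at $x_0$.

**Step 1: Localization.** Let $t\ge r_h^2$ and $\bar B_{3t^3}(y)\subset Q_R$, and put $x_0=y+te$. On $\mathcal G$, (5.2) and Proposition 7.3(a) show that $\hat m_K(x_0)$ and $\min_{\bar B_{\sqrt t}(x_0)}m_K$ differ by at most $C\sqrt t$. By Proposition 9.1 and stationarity, with probability at least $1-2e^{-h}$ the event $\mathcal G$ occurs and
$$|\hat m_K(y+te)-\phi_e(t)|\le Ch\sqrt t\tag{9.1}$$
holds for $K=y+P_e(t^3)$.

On $\mathcal G$, this estimate extends to every thick source in $Q_R$ that agrees with $y+\mathbb H_e$ in $B_{t^3}(y)$. To see this, apply (8.1) to the two sources in both orders, with $\eta=t^{-1/2}$ and $U=B_{t^3/2}(x_0)\setminus(y+\mathbb H_e)$. The flat part of $\partial U$ contributes zero, and the spherical part at most $Ct-ct^2<0$.

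**Step 2: Approximate additivity.** Let $t$ be large and $\sqrt t\le s\le t$. In Steps 2 and 3 we use $R=t^5$, $h=C\log R$ and $K=P_e(t^4)$. Put $K'=K+te$ and $x_0=(t+s)e$.

Apply Step 1 on a net of unit mesh and use Proposition 7.3(a). With positive probability, the following identities all hold up to errors $O(\sqrt t\log t)$:
$$\hat m_K=\phi_e(t)\ \text{ on }\{x\cdot e=t\}\cap\bar B_{t^3}(x_0),\qquad\hat m_K(x_0)=\phi_e(t+s),\qquad\hat m_{K'}(x_0)=\phi_e(s).$$
Apply (8.1) in both orders, with $\eta=t^{-1/2}$ and $U=B_{t^3}(x_0)\setminus(te+\mathbb H_e)$. On the flat part of $\partial U$ we have $\hat m_{K'}=0$. The spherical part contributes at most $Ct-ct^2$. Hence
$$|\phi_e(t+s)-\phi_e(t)-\phi_e(s)|\le C\sqrt t\log t.$$

The case $s=t$ shows that $\lim_k2^{-k}\phi_e(2^kt)$ exists for all $t>0$, and that it is within $C\sqrt t\log t$ of $\phi_e(t)$ for large $t$. The general case shows that the limit is additive in $t$. It lies between $ct$ and $Ct$, by (V3) and Proposition 7.3(a). So it equals $\mu(e)t$ for some $\mu(e)\in[c,C]$, and
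$$|\phi_e(t)-\mu(e)t|\le C\sqrt t\log t.\tag{9.2}$$

**Step 3: Continuity.** Let $e'$ be close to $e$. Take $K'=P_{e'}(t^4)$, $x_0=te$, $U=B_{t^3}(x_0)\setminus(\mathbb H_e\cup\mathbb H_{e'})$ and $\eta^2=C_5|e-e'|$. On the flat parts of $\partial U$,
$$\mathcal E(y)\le\hat m_K(y)\le C|e-e'|\,(t+|y-x_0|)+Ch.$$
For large $C_5$, the penalty in (8.1) absorbs the term containing $|y-x_0|$. The contribution of the spherical part is negative for large $t$. Divide (8.1) by $t$, use (9.1) and (9.2), and let $t\to\infty$. This gives $(1-\eta)\mu(e)\le\mu(e')+C|e-e'|$. By symmetry, $|\mu(e)-\mu(e')|\le C|e-e'|^{1/2}$.

Next, let $\mu'$ belong to the field $F+\xi$. Use the two-field version of (8.1) in both orders, with $K'=K$, $x_0=te$, $U=B_{t^3}(x_0)\setminus\mathbb H_e$ and $\eta=t^{-1/2}$. Since $h=O(\log t)$, it applies whenever $|\xi|\le t^{-C}$. It gives $|\mu-\mu'|\le Ct^{-1/2}\log t$. For small $\xi$, the choice $t=|\xi|^{-1/C}$ yields the Hölder bound in the force.

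**Step 4: Uniformity.** For $t\le r_h^2$, the claim follows from Proposition 7.3(a). For the remaining range, apply Step 1, with $R^5$ in place of $R$, to the sources $y+P_e(t^3)$. Here $(e,y,t)$ runs through an $R^{-4}$-net of the set $\{|e|=1,\ |y|\le CR,\ r_h^2\le t\le CR\}$. The total probability of failure is at most $R^Ce^{-h}\le e^{-h/2}$.

Now (9.2), Step 3 and Proposition 7.3(a),(b) give the estimate for all values of the parameters. The second paragraph of Step 1 extends it to all the sources in the statement. ∎

### 9.3. Proof of Theorem 4.1

It suffices to prove (a) and (b) for admissible $(R,h)$, with $r=r_h$ and with probability at least $1-2e^{-h/2}$. One then replaces $h$ by $Ch$.

**Half-spaces.** Work on the event of Proposition 9.2. With $K=P_e(R^4)\subset\mathbb H_e$, Proposition 7.3(c) gives $\mathcal T_{r_h}(x,\mathbb H_e)\le\hat m_K(x)+Ch$.

For the lower bound, let $K'=K\cup\{R^4\le|y|\le3R^4\}$. Lemma 5.1 with $W=B_{R^4}\setminus\mathbb H_e$ gives $\mathscr R_t(\mathbb H_e)\cap B_{R^4}\subset S_t^{K'}$. Hence $\mathcal T_{r_h}(x,\mathbb H_e)\ge\hat m_{K'}(x)$. Proposition 9.2 applies to both $K$ and $K'$, which proves (b).

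**Compact sets.** Work on the event of Proposition 9.2 for $(R^2,h)$. Let $K\subset Q_R$ be thick and let $\bar m=\bar{\mathcal T}(\cdot,K)$. By Proposition 7.3(c), we have to show
$$|\hat m_K-\bar m|\le C\eta R\quad\text{on }Q_R,\qquad\eta=(h^2/R)^{1/8}.$$
Both functions are bounded on $Q_R$ by some $T_0=CR$, so we may assume $\eta\le\frac18$. With a large constant $A$, put
$$t=Ah^2\eta^{-2},\qquad\varrho=At\eta^{-2},\qquad\lambda=\frac{A\varrho^2}{\eta t}=A^4\eta R.$$
Note that $h\sqrt t=\eta t/\sqrt A$ and $\varrho^2/\lambda=\eta t/A$. Given $x$ and $e$, we will use the source $P=x-te+P_e(R^8)$ and the domain $U=B_\varrho(x)\setminus P$. For $|x|=O(R)$, Proposition 9.2 gives
$$|\hat m_P(x)-\mu(e)t|\le C\eta t/\sqrt A.\tag{9.3}$$

*Upper bound.* Let $f=\hat m_K\wedge T_0$, and let $(x,y)$ maximize
$$(1-2\eta)f(x)-\bar m(y)-|x-y|^2/2\lambda.$$
Since $\bar m$ is Lipschitz and grows linearly, a maximum exists, and it satisfies $|x-y|\le C\lambda$ and $|x|=O(R)$. If $\operatorname{dist}(x,K)\le C\lambda$, the maximum is $O(\lambda)$, and the upper bound follows.

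Otherwise $y\notin K$ and $B_\varrho(x)\cap K=\emptyset$. Write $p=(x-y)/\lambda=|p|e$. The equation for $\bar m$ gives $|p|\ge\mu(e)$. By maximality in $x$, every point $x'$ in the flat part of $\partial U$ satisfies
$$(1-2\eta)\big(f(x')-f(x)\big)\le-\mu(e)t+\eta t/A.$$
Apply (8.1) to the pair $(K,P)$ with $T=f(x)$. On the spherical part of $\partial U$, the penalty is $c\eta^2\varrho=cAt\ge2\mu(e)t$. Since $(1-\eta)/(1-2\eta)\ge1+\eta$, we obtain
$$\hat m_P(x)\ge(1+\eta)\big(\mu(e)t-\eta t/A\big)-Ch.$$
For large $A$, this contradicts (9.3).

*Lower bound.* Let $(x,y)$ maximize
$$(1-2\eta)(\bar m\wedge T_0)(y)-\hat m_K(x)-|x-y|^2/2\lambda.$$
By (V3), $\hat m_K$ grows at least linearly. So again $|x-y|\le C\lambda$ and $|x|=O(R)$, and we are done if $\operatorname{dist}(x,K)\le C\lambda$.

Otherwise, write $p=(y-x)/\lambda=|p|e$, with $e$ arbitrary if $p=0$. Since $\bar m\wedge T_0$ is a subsolution, $|p|\le(1-2\eta)\mu(e)$. By maximality in $x$,
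$$\hat m_K\ge\hat m_K(x)-|p|t-\eta t/A\quad\text{on }\bar U.$$
Apply (8.1) to the pair $(P,K)$ with $T=\hat m_P(x)\le Ct$. The function $\hat m_P$ vanishes on the flat part of $\partial U$, and the penalty exceeds $T$ on the spherical part. Hence
$$(1-\eta)\hat m_P(x)\le(1-2\eta)\mu(e)t+\eta t/A+Ch.$$
For large $A$, this again contradicts (9.3). ∎

## 10. Planar media and sparse obstacles satisfy the criterion

### 10.1. In the plane, growth of the bulk suffices

**Proposition 10.1.** *Let $d=2$. Assume (P1), (P2), and (P□) without condition (B2). Then the full criterion (P□) holds at a larger scale.*

*Proof.* Define good sites as in Section 7.1. Inequality (7.2) uses only (B1), and it holds for every filling scale of at least $M$.

Let $L'$ be large. Consider the rectangles $L'([-5,5]\times[j-\frac12,j+\frac12])$ for $j\in\{0,\pm2,\pm4\}$, together with their rotations by a right angle. Let $E'$ be the event that each of them is crossed lengthwise by a path of good cells centered in it. If a crossing is missing, a bad path crosses that rectangle the short way. Hence, for large $L'$, we have $E'\in\mathcal F(Q_{7L'})$ and $\mathbb P[E']\ge1-p_0(2,7)$.

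On $E'$, the crossings form a connected network of at most $n=\lceil(10L'/L)^2\rceil$ cells. It contains a cell inside $Q_{L'}$ and surrounds $Q_{3L'}$. We fill at the scale $M'=\max\{M,\,20L',\,2n\tau+1\}$. By (7.2), once one cell of the network is filled, all of $Q_{3L'}$ is filled within time $n\tau$. In particular, (B1) holds at scale $L'$ with time $(n+1)\tau$.

For (B2), let $K$ be a source with $\operatorname{dist}(K,Q_{7L'})\ge4$ and $t=\min_{Q_{L'}}m_K<\infty$. Since $m_K$ has no positive finite local minimum, $S^K_{t+1}$ contains a path from $Q_{L'}$ to $\partial Q_{3L'}$. After a rotation by a multiple of a right angle, a subpath $\gamma$ crosses $[-3L',3L']\times[L',3L']$ from bottom to top.

This subpath separates the two ends of the strip $\Sigma=\mathbb R\times(L',3L')$. Let $\Sigma_+$ be the component of $\Sigma\setminus\gamma$ that contains the right end. Let $z_0,z_1,\dots$ be the good crossing with $j=2$, ordered from left to right, and let $t_k=t+1+k\tau$. We claim that
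$$\Box_{z_k}\cap\Sigma_+\subset[S^K_{t_k}].$$

For $k=0$ the left side is empty. Assume the claim for $k$. Let $Z$ be the seed of $z_k$ and let $W=\Sigma_+\setminus[S^K_{t_k}]$. Then $Z\cap W=\emptyset$ and $\partial W\cap\Sigma\subset S^K_{t_k}$. By (V3), the evolution of $Z$ stays in $\Sigma$ until time $\tau+1$, since $L'$ is large. So Lemma 5.1 gives
$$\mathscr R_\tau(Z)\cap W\subset S^K_{t_{k+1}}.$$

Suppose that some $y\in\Box_{z_{k+1}}\cap\Sigma_+$ is not in $[S^K_{t_{k+1}}]$. Then a path of diameter greater than $M$ starts at $y$ and avoids this set. By (B1), it meets $\mathscr R_\tau(Z)$ before leaving $\bar B_M(y)\subset\Sigma$. The meeting point lies in $W$, which is a contradiction. This proves the claim.

The last cell of the crossing lies entirely in $\Sigma_+$. Therefore $Q_{L'}\subset[S^K_{t+1+2n\tau}]$, which gives (B2). ∎

*Proof of Corollary 1.2.* By [FI26, Theorem 4.1], the box criterion of that paper implies the effective minimum speed assumption of [FI25], as stated in [FI26, Section 3.5]. We use this assumption at scale $L$, for the fat set $\bar B_L$ and the region $\bar B_{5L}$.

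It provides events in $\mathcal F(Q_{NL})$, with $N$ independent of $L$, whose probability tends to one as $L\to\infty$. On these events there is a stable set $Z\subset\bar B_L$ with
$$\bar B_L\subset\operatorname{hull}\mathscr R_{CL}(Z),\qquad(\mathscr R_t(Z)\cap\bar B_{5L})+\bar B_L\subset\operatorname{hull}\mathscr R_{t+CL}(Z)\quad\text{for all }t\ge0.$$

Suppose that $\bar B_{kL}\subset\operatorname{hull}\mathscr R_t(Z)$ with $k\le4$. For a point of $\bar B_{(k+1)L}$ outside this hull, the radial segment to $\bar B_{kL}$ meets $\mathscr R_t(Z)$. Hence $\bar B_{(k+1)L}\subset\operatorname{hull}\mathscr R_{t+CL}(Z)$. It follows that $Q_{3L}\subset\operatorname{hull}\mathscr R_\tau(Z)$ with $\tau=5CL$. By (V3), this gives (B1) with a deterministic $M$.

Condition (B1) is preserved when $\xi\ge0$ is added to $F$. So Proposition 10.1 and Theorem 4.1 apply to $F+\xi$, with data that are locally uniform in $\xi$. ∎

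### 10.2. Sparse obstacles in every dimension

**Proposition 10.2.** *There are $C_d,c_d>0$ with the following property. Let $F_0>0$ and $L_*=C_d\max\{1,F_0^{-1}\}$. If $F\equiv F_0$ over $Q_{L_*}$ with probability at least $1-c_d$, then (P□) holds.*

*Proof.* Let $L=L_0\max\{1,F_0^{-1}\}$ with a large dimensional constant $L_0$. Put $N=\lceil4\sqrt d\rceil+1$ and $\tau=6\sqrt d\,L/F_0$. Let $E$ be the event that $F\equiv F_0$ over $Q_{NL}$, and take $L_*=NL$ and $c_d=p_0(d,N)$.

On $E$, the ball $\bar B_L$ is stable, and the balls $\bar B_{L+F_0s/2}$ form a subflow up to time $\tau$. This gives (B1).

For (B2), let $K$ and $t$ be as in that condition. Choose $t_0\ge0$ with $t-3\tau\le t_0<\min_{Q_{3L}}m_K$. Apply Proposition 6.1(b) with $U=\operatorname{int}Q_L$, $r=L$ and $t_1=t_0+F_0^{-2}e^{cF_0L}$, where $c$ is the dimensional decay rate in that proposition. With dimensional constants $C$ and $\tilde C$, it gives
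$$\max_{Q_L}\,(m_K\wedge t_1)\le t+CL/F_0\le t_0+\tilde CL/F_0.$$
Since $F_0L\ge L_0$, the right side is less than $t_1$ for large $L_0$. So $Q_L\subset S^K_{t+M}$ with $M=CL/F_0$. ∎

*Proof of Theorem 1.3.* The field $F=F_{uni}-F_{obst}$ is bounded and Lipschitz and satisfies (P1) and (P2). It equals $F_0=F_{uni}$ over $Q_{L_*}$ with probability at least $\exp(-\rho(2L_*+1)^d)$. This exceeds $1-c_d$ if $\rho\le\rho_0$ and $F_{uni}\ge C_*\rho^{1/d}$, for suitable dimensional constants $\rho_0$ and $C_*$. Proposition 10.2 and Theorem 4.1 apply, with data that are locally uniform in $F_{uni}$. ∎

## References

[AC18] S. Armstrong and P. Cardaliaguet. Stochastic homogenization of quasilinear Hamilton–Jacobi equations and geometric motions. *J. Eur. Math. Soc.* 20 (2018).

[Ale97] K. S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. *Ann. Probab.* 25 (1997).

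[AP96] P. Antal and A. Pisztora. On the chemical distance for supercritical Bernoulli percolation. *Ann. Probab.* 24 (1996).

[BDM69] E. Bombieri, E. De Giorgi and M. Miranda. Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche. *Arch. Ration. Mech. Anal.* 32 (1969).

[CCMS24] O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze. Mean curvature flow with generic initial data. *Invent. Math.* 237 (2024).

[CDO22] L. Courte, P. Dondl and M. Ortiz. A proof of Taylor scaling for curvature-driven dislocation motion through random arrays of obstacles. *Arch. Ration. Mech. Anal.* 244 (2022).

[CIL92] M. G. Crandall, H. Ishii and P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. *Bull. Amer. Math. Soc.* 27 (1992).

[CM14] L. A. Caffarelli and R. Monneau. Counter-example in three dimension and homogenization of geometric motions in two dimension. *Arch. Ration. Mech. Anal.* 212 (2014).

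[ES91] L. C. Evans and J. Spruck. Motion of level sets by mean curvature. I. *J. Differential Geom.* 33 (1991).

[Fel19] W. M. Feldman. Mean curvature flow with positive random forcing in 2-d. arXiv:1911.00488.

[FI25] J. Fischer and J. Ingmanns. Quantitative homogenization of forced geometric motions through random fields of obstacles. arXiv:2603.12179.

[FI26] J. Fischer and J. Ingmanns. A sufficient criterion for ballistic behavior of forced geometric motions in random environments. arXiv:2611.32724.

[Gig06] Y. Giga. *Surface Evolution Equations: A Level Set Approach.* Birkhäuser, 2006.

[HH18] R. Haslhofer and O. Hershkovits. Singularities of mean convex level set flow in general ambient manifolds. arXiv:1508.00840.

[Hui90] G. Huisken. Asymptotic behavior for singularities of the mean curvature flow. *J. Differential Geom.* 31 (1990).

[Kes93] H. Kesten. On the speed of convergence in first-passage percolation. *Ann. Appl. Probab.* 3 (1993).

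[LS05] P.-L. Lions and P. E. Souganidis. Homogenization of degenerate second-order PDE in periodic and almost periodic environments and applications. *Ann. Inst. H. Poincaré Anal. Non Linéaire* 22 (2005).

[Tru72] N. S. Trudinger. A new proof of the interior gradient bound for the minimal surface equation in $n$ dimensions. *Proc. Natl. Acad. Sci. USA* 69 (1972).
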